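\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\Lie}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title{Ergodic potential wells near a harmonic oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katok showed in 1973 that an arbitrarily small perturbation of the Hamiltonian of a harmonic oscillator can make its energy surfaces ergodic. His perturbation depends on the momenta. We prove that, in two degrees of freedom and on a given energy surface, it is enough to perturb the potential. Every planar harmonic potential is a $C^\infty$-limit of strictly convex potentials whose flow at the prescribed energy is ergodic and has exactly two periodic orbits. This follows from a realization theorem: if the Hill region is a disk and the Jacobi metric has positive curvature, then every small time-reversible perturbation of the energy surface has the same dynamics as an energy surface of a nearby potential. We also obtain nearly harmonic potentials with positive metric entropy.
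\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider a particle moving in a smooth potential well in the plane. Its Hamiltonian is
\begin{equation}\label{H}
H_V(q,p)=\frac{|p|^2}{2}+V(q),\qquad q,p\in\R^2,
\end{equation}
and the symplectic form is $dp_1\wedge dq_1+dp_2\wedge dq_2$. We fix a regular value $E$ of $V$ and assume that the Hill region $\K=\{V\le E\}$ is diffeomorphic to a closed disk. Then $\Sigma_V=H_V^{-1}(E)$ is a three-sphere. The restriction of the symplectic form to $\Sigma_V$ is denoted by $\omega_V$, and the orbits are the integral curves of $\ker\omega_V$. The time reversal $R(q,p)=(q,-p)$ preserves $\Sigma_V$ and satisfies $R^*\omega_V=-\omega_V$. The basic example is the harmonic potential
\begin{equation}\label{V0}
V_0(q)=\frac{\alpha_1^2q_1^2+\alpha_2^2q_2^2}{2},\qquad \alpha_1,\alpha_2>0.
\end{equation}

A question that goes back to the ergodic hypothesis is whether a weak anharmonic force can make the motion of coupled oscillators ergodic on an energy surface. For typical systems this is prevented by KAM tori, see Markus and Meyer \cite{MM}. On the other hand, A. Katok \cite{Katok} found Hamiltonians, arbitrarily close to $H_{V_0}$, whose energy surfaces are ergodic and carry only two periodic orbits. Two is the least possible number, by theorems of Weinstein \cite{Weinstein} near an equilibrium and of Hofer, Wysocki and Zehnder \cite{HWZ} on any strictly convex energy surface. Katok's Hamiltonians are limits of oscillators written in more and more distorted canonical coordinates, so they are not of the form \eqref{H}. As far as we know, it has remained open whether such examples exist among mechanical systems, and even whether any smooth convex potential well in the plane has an ergodic energy surface.

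Ergodic systems of the form \eqref{H} are known on the two-torus. Knauf \cite{Knauf} treated potentials with Coulomb singularities, and Donnay and Liverani \cite{DL} found several classes of scattering potentials, including smooth ones. These examples are hyperbolic and far from integrable. For potential wells, natural candidates have failed. Dahlqvist and Russberg \cite{DR} found a stable orbit in the potential $q_1^2q_2^2$, and Turaev and Rom-Kedar \cite{TR} showed that smoothing the walls of a dispersing billiard can create elliptic islands.

The difficulty is that a potential cannot be changed locally in phase space: a change near one point of $\K$ acts on the orbits passing there in every direction. The known ways of prescribing the dynamics avoid this. Burago and Ivanov \cite{BI} realize perturbations of return maps by Finsler metrics, which depend on the direction, and Tao \cite{Tao} embeds a given flow as an invariant submanifold of a potential well of high dimension. We shall see that in two degrees of freedom, under a curvature condition, the only local constraint imposed by \eqref{H} on the dynamics at a fixed energy is reversibility.

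\subsection{Main results}
Our first result is the mechanical version of Katok's theorem. Ergodicity and entropy always refer to the Liouville measure.

\begin{thm}\label{thm:ergodic}
Let $V_0$ be as in \eqref{V0} and let $E>0$. For every integer $r\geq2$ and every $\delta>0$ there exists a smooth strictly convex potential $V:\R^2\to\R$ such that
\begin{itemize}
\item[(i)] $V-V_0$ has compact support and $\|V-V_0\|_{C^r}<\delta$;
\item[(ii)] the flow of $H_V$ on $\Sigma_V$ is ergodic;
\item[(iii)] $\Sigma_V$ carries exactly two periodic orbits.
\end{itemize}
\end{thm}

The main step is a statement that does not require $V$ to be close to an integrable potential. Consider the condition
\begin{equation}\label{curv}
(E-V)\Delta V+|\nabla V|^2>0\quad\mbox{on }\K.
\end{equation}
It says that the Jacobi metric $2(E-V)|dq|^2$ has positive curvature, and it holds whenever $\Delta V>0$. We call a two-form $\omega$ \emph{reversible} if $R^*\omega=-\omega$. Every $R$-invariant hypersurface close to $\Sigma_V$ gives rise to a closed reversible two-form on $\Sigma_V$ close to $\omega_V$.

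\begin{thm}\label{thm:real}
Let $V$ be a smooth potential and let $E$ be a regular value such that $\K$ is diffeomorphic to a closed disk and \eqref{curv} holds. Given an integer $r\ge 0$ and $\delta>0$, there exists a $C^\infty$-neighborhood of $\omega_V$ with the following property. For every closed reversible two-form $\omega$ on $\Sigma_V$ in this neighborhood, there are a smooth potential $W$ and a smooth diffeomorphism $\Phi:\Sigma_W\to\Sigma_V$ such that
\begin{itemize}
\item[(i)] $W-V$ has compact support, $\|W-V\|_{C^r}<\delta$ and $\{W\le E\}=\K$;
\item[(ii)] $\Phi\circ R=R\circ\Phi$ and $\Phi^*\omega=\omega_W$.
\end{itemize}
In particular, $\Phi$ maps the orbits of $H_W$ on $\Sigma_W$ onto the integral curves of $\ker\omega$.
\end{thm}

Together with the solution of Herman's positive entropy conjecture by Berger and Turaev \cite{BT}, this gives a second application.

\begin{thm}\label{thm:entropy}
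Let $V_0,E,r,\delta$ be as in Theorem \ref{thm:ergodic}. There exists a smooth strictly convex potential $V$ satisfying Theorem \ref{thm:ergodic}-(i) whose flow on $\Sigma_V$ has positive metric entropy.
\end{thm}

\begin{rem}
These theorems concern one prescribed energy, two degrees of freedom and $C^\infty$ potentials. We make no claim about neighboring energies, higher dimensions or real-analytic potentials.
\end{rem}

Theorem \ref{thm:real} is proved by a Nash--Moser iteration. Its closest precedent is Guillemin's construction of Zoll metrics \cite{Guillemin}, where the flow to be realized is periodic. Here the linearized equation has to be solved along flows about which nothing is known. We expand it in the angle of the momentum, following Guillemin and Kazhdan \cite{GK}, and solve for one Fourier mode at a time by H\"ormander's $L^2$ method \cite{Hormander}. Paternain, Salo and Uhlmann \cite{PSU} showed that in non-positive curvature a recursion of this kind is a contraction from low modes to high modes. In positive curvature we run it in the opposite direction, and show that it loses only a fixed number of derivatives, even at the boundary of the Hill region.

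Section \ref{sec:coord} transfers the problem to a fixed three-sphere. The linearized equation is solved in section \ref{sec:linear}, and Theorem \ref{thm:real} is proved in section \ref{sec:NM}. Sections \ref{sec:ergodic} and \ref{sec:entropy} contain the proofs of Theorems \ref{thm:ergodic} and \ref{thm:entropy}. Appendix \ref{sec:app} collects some facts on radial functions.

\section{Energy surfaces in conformal coordinates}\label{sec:coord}

Let $V$ be as in Theorem \ref{thm:real}. We identify $\R^2$ with $\C$ and denote the closed unit disk by $\D$. Since $\partial\K$ is smooth, a Riemann map of the interior of $\K$ extends to a diffeomorphism $\varrho:\D\to\K$. Since $E$ is a regular value, the equation
$$
e^{2\varphi_0(z)}(1-|z|^2)=2\big(E-V(\varrho(z))\big)|\varrho'(z)|^2
$$
defines $\varphi_0\in C^\infty(\D,\R)$. Given any $\varphi\in C^\infty(\D,\R)$, let
\begin{equation}\label{Vphi}
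V_\varphi:=E-(E-V)e^{2u},
\end{equation}
where $u\in C_c^\infty(\R^2)$ is obtained from $(\varphi-\varphi_0)\circ\varrho^{-1}$ by a fixed linear extension operator, continuous in every $C^r$-norm and with supports in a fixed compact set. The Hill region of $V_\varphi$ is again $\K$. Let $S^3=\{(z,w)\in\C^2:|z|^2+|w|^2=1\}$ and $R(z,w)=(z,-w)$. The map
\begin{equation}\label{iota}
S^3\to\Sigma_{V_\varphi},\qquad (z,w)\mapsto(q,p)=\Big(\varrho(z),\,e^{\varphi(z)}w/\overline{\varrho'(z)}\Big),
\end{equation}
is a diffeomorphism commuting with $R$. It pulls $p\cdot dq$ and $\omega_{V_\varphi}$ back to
$$
\lambda_\varphi:=e^{\varphi}\re(\bar w\,dz)\qquad\mbox{and}\qquad\omega_\varphi:=d\lambda_\varphi.
$$

Put $\zeta:=e^\varphi w$ and $U:=e^{2\varphi}(1-|z|^2)$, so that $S^3$ is given by $|\zeta|^2=U(z)$. The kernel of $\omega_\varphi$ is spanned by the Hamiltonian vector field of $(|\zeta|^2-U)/2$, namely
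$$
X=X_++X_-,\qquad X_+=\zeta\partial_z+U_z\partial_{\bar\zeta},\qquad X_-=\bar\zeta\partial_{\bar z}+U_{\bar z}\partial_\zeta .
$$
We have $\lambda_\varphi(X)=U$ and $R_*X=-X$. Both $X_+$ and $X_-$ are divergence free and annihilate $|\zeta|^2-U$. Hence they preserve the Liouville measure. This is a constant multiple of $dA(z)\,d\theta$, $\theta=\arg w$, which is the round measure of $S^3$. Therefore $X_+^*=-X_-$ in $L^2(S^3)$.

In the coordinates $(z,w)$, let
$$
\eta_+=w\partial_z-\bar z\partial_{\bar w},\quad \eta_-=\bar w\partial_{\bar z}-z\partial_w,\quad N=w\partial_w-\bar w\partial_{\bar w},\quad T=z\partial_z-\bar z\partial_{\bar z}+N.
$$
Then
\begin{equation}\label{Xpm}
X_\pm=e^\varphi\big(\eta_\pm\mp(\eta_\pm\varphi)N\big),\qquad [\eta_+,\eta_-]=T-2N.
\end{equation}
The fields $\eta_+,\eta_-,T-2N$ form a frame of the complexified tangent bundle of $S^3$. It follows that $X_+,X_-,N,T$ span this bundle at every point.

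\subsection{Fourier modes}
Every $f\in C^\infty(S^3,\C)$ splits as $f=\sum_{k\in\Z}f_k$, with $Nf_k=kf_k$. We write $f_k=e^{ik\theta}\hat f_k(z)$. The function $f$ is even (odd) under $R$ if and only if it has only even (odd) modes. For $k\ge0$, the smooth functions of mode $k$ are exactly those of the form $\zeta^kh(z)$ with $h\in C^\infty(\D,\C)$, see Appendix \ref{sec:app}. In particular, we regard $C^\infty(\D)$ as the space of smooth functions of mode $0$ on $S^3$. Writing $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$, we have
\begin{equation}\label{modes}
X_+(\zeta^kh)=\zeta^{k+1}\partial h,\qquad X_-(\zeta^kh)=\zeta^{k-1}(U\bar\partial h+kU_{\bar z}h),\qquad k\geq 1.
\end{equation}

\subsection{Norms}
Let $L=1-\Delta_{S^3}$. We denote by $|f|_s$ the $C^s$-norm on $S^3$, by $\|f\|$ the $L^2$-norm, and by $\|f\|_s=\|L^{s/2}f\|$ the Sobolev norm. The self-adjoint operators $L,N,T$ commute, and $\Lambda:=1+|N|+|T|$ is bounded by a multiple of $L^{1/2}$.

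The function
$$
\kappa:=-\partial\bar\partial\log U=\frac1{(1-|z|^2)^2}-2\varphi_{z\bar z}
$$
equals $\frac14|\varrho'|^2\big[((E-V)\Delta V+|\nabla V|^2)/(E-V)^2\big]\circ\varrho$ when $\varphi=\varphi_0$. By \eqref{curv} and \eqref{app1}, there are $\kappa_0>0$ and a set $\U=\{\varphi\in C^\infty(\D,\R):|\varphi-\varphi_0|_4<\delta_0\}$, $\delta_0>0$, such that
\begin{equation}\label{kappa}
\kappa\ge\frac{\kappa_0}{(1-|z|^2)^2}\ge\kappa_0\qquad\mbox{for every }\varphi\in\U.
\end{equation}
From now on $\varphi\in\U$. The symbol $\lesssim$ hides constants that may depend on the orders of the norms, but not on $\varphi\in\U$ or on the mode $k$.

\section{The linearized equation}\label{sec:linear}

In this section, we solve
\begin{equation}\label{lin}
X\chi+U\psi=F,
\end{equation}
where $F\in C^\infty(S^3,\R)$ is even, and the unknowns are an odd function $\chi$ on $S^3$ and a function $\psi$ on $\D$. The estimates are expressed in terms of
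$$
B_s:=\|F\|_s+|\varphi|_{s+4}\|F\|.
$$
Since $|\varphi|_4$ is bounded, the interpolation inequalities for the two scales of norms give
\begin{equation}\label{interp}
(1+|\varphi|_{i+4})B_s\lesssim B_{s+i},\qquad i,s\ge0.
\end{equation}

The positive modes of \eqref{lin} are
\begin{equation}\label{rec}
X_+\chi_{k-1}+X_-\chi_{k+1}=F_k,\qquad k=2,4,6,\ldots
\end{equation}
We first assume that $F$ has finitely many modes. We set $\chi_k=0$ for large $k$ and solve \eqref{rec} downwards.

\subsection{The descending recursion}
For even $k\ge2$, consider the following operator on the open disk and its formal adjoint:
$$
A_k=\partial-\frac k2\,\partial\log U,\qquad A_k^*=-\bar\partial-\frac k2\,\bar\partial\log U.
$$
Their commutator is $A_kA_k^*-A_k^*A_k=k\kappa$. By Hardy's inequality both are bounded from $H^1_0(\D)$ to $L^2(\D)$. Hence
\begin{equation}\label{GK}
\|A_k^*v\|^2=\|A_kv\|^2+k\int_\D\kappa|v|^2,\qquad v\in H^1_0(\D).
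\end{equation}
By \eqref{kappa}, $\|A_k^*v\|$ controls $\|v/(1-|z|^2)\|$, and therefore also $\|\bar\partial v\|$. So for each $k$ it is an equivalent norm on $H_0^1(\D)$.

Write $\chi_{k-1}=\zeta^{k-1}h_{k-1}$ and $y_{k-1}:=U^{k/2}h_{k-1}=U^{1/2}\hat\chi_{k-1}$. By \eqref{modes}, equation \eqref{rec} is the second equation of the system
\begin{equation}\label{sys}
y_{k-1}=A_k^*v_k,\qquad A_ky_{k-1}-A_k^*y_{k+1}=\hat F_k .
\end{equation}
The first equation selects one particular solution. Given $y_{k+1}\in L^2(\D)$, the Lax--Milgram theorem provides a unique $v_k\in H^1_0(\D)$ such that
\begin{equation}\label{LM}
\langle A_k^*v_k,A_k^*u\rangle=\langle\hat F_k,u\rangle+\langle y_{k+1},A_ku\rangle,\qquad\forall u\in H_0^1(\D).
\end{equation}
Then $y_{k-1}:=A_k^*v_k$ lies in $L^2(\D)$, and \eqref{sys} holds in the sense of distributions. This defines all $v_k$ and $y_{k-1}$, linearly in $F$.

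Let us check that the functions $\chi_{k-1}$ are smooth. We let the circle act on a function $u$ on $\D$ carrying the index $j$ by $u\mapsto e^{ijt}u(e^{it}z)$, where $\varphi$ carries the index $0$. The generator is $iT$, where $T=z\partial-\bar z\bar\partial+j$, in agreement with the operator $T$ on $S^3$. Rotating $\varphi,\hat F_k,y_{k+1}$ in this way rotates $v_k$ and $y_{k-1}$. The solution of \eqref{LM} depends smoothly on $(\varphi,\hat F_k,y_{k+1})\in C^1\times L^2\times L^2$. By downward induction on $k$, we obtain
$$
T^jv_k\in H^1_0(\D),\qquad T^jy_{k-1}\in L^2(\D),\qquad\forall j\ge0.
$$
Suppose that $h_{k+1}\in C^\infty(\D)$. By \eqref{modes} and \eqref{rec}, $\partial h_{k-1}\in C^\infty(\D)$. Taking the Cauchy transform of a smooth extension, we write $h_{k-1}$ as the sum of a function in $C^\infty(\D)$ and an antiholomorphic function. All angular derivatives of the latter are square integrable with the weight $(1-|z|^2)^k$, so its Taylor coefficients decay faster than any power. Hence $h_{k-1}\in C^\infty(\D)$. We conclude that
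$$
\chi^+:=\chi_1+\chi_3+\ldots
$$
is a finite sum of smooth functions on $S^3$.

\begin{lem}\label{lem:weighted}
For every integer $s\ge0$, we have $\big\||w|\Lambda^s\chi^+\big\|\lesssim B_s$.
\end{lem}

\begin{proof}
Suppose that $v\in H_0^1(\D)$ and $y,y',a,g\in L^2(\D)$ satisfy
\begin{equation}\label{sys2}
y=A_k^*v+a,\qquad A_ky-A_k^*y'=g.
\end{equation}
Testing the second equation with $v$ gives $\langle y,A_k^*v\rangle=\langle y',A_kv\rangle+\langle g,v\rangle$. Expanding $\|a\|^2=\|y-A_k^*v\|^2$ and using \eqref{GK}, we find
$$
\|y\|^2+k\int_\D\kappa|v|^2=\|a\|^2+2\re\langle y',A_kv\rangle-\|A_kv\|^2+2\re\langle g,v\rangle .
$$
Therefore
\begin{equation}\label{energy}
\|y\|^2-\|y'\|^2+\frac{k\kappa_0}2\|v\|^2\le\|a\|^2+\frac{2}{k\kappa_0}\|g\|^2 .
\end{equation}

The operator $A_k+k\varphi_z$ does not depend on $\varphi$ and commutes with the circle action, and so does its adjoint. Applying $T^j$ to \eqref{sys}, we see that $(v,y,y')=(T^jv_k,T^jy_{k-1},T^jy_{k+1})$ satisfies \eqref{sys2} with
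$$
\begin{aligned}
a&=-k\sum_{i=1}^j\binom ji(T^i\varphi)_{\bar z}\,T^{j-i}v_k,\\
g&=T^j\hat F_k+k\sum_{i=1}^j\binom ji\Big((T^i\varphi)_z\,T^{j-i}y_{k-1}-(T^i\varphi)_{\bar z}\,T^{j-i}y_{k+1}\Big).
\end{aligned}
$$
For integers $j,m\ge0$, let
$$
Q_{j,m}^2:=\sum_{k=2,4,\ldots}k^{2m}\big(\|T^jy_{k-1}\|^2+k^2\|T^jv_k\|^2\big).
$$
We multiply \eqref{energy} by $k^{2m+1}$ and sum over $k$. Since $k^{2m+1}-(k-2)^{2m+1}\ge2k^{2m}$, the left-hand side controls $Q_{j,m}^2$. By \eqref{app1}, $\|T^i\varphi\|_{C^1(\D)}\lesssim|\varphi|_{i+2}$. We obtain
$$
Q_{j,m}\lesssim\|F\|_{j+m}+\sum_{i=1}^j|\varphi|_{i+2}\,Q_{j-i,m+1}.
$$
By \eqref{interp}, $|\varphi|_{i+2}B_{j-i+m+1}\lesssim B_{j+m}$ for $1\le i\le j$. Induction on $j$ now gives $Q_{j,m}\lesssim B_{j+m}$ for every $j$ and $m$. Finally, $|w|\hat\chi_{k-1}=e^{-\varphi}y_{k-1}$, and multiplication by $|w|$ commutes with $N$ and $T$. The lemma follows from the Leibniz rule and \eqref{interp}.
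\end{proof}

\subsection{Sobolev estimates}
Lemma \ref{lem:weighted} controls the derivatives along $N$ and $T$ only, and with a weight that vanishes over the boundary of the Hill region. We first remove the weight. Since $\eta_+(z\bar w)=2|w|^2-1$ and $\eta_+$ preserves the round measure, every smooth $f$ satisfies
$$
\|f\|^2=2\|wf\|^2+\int_{S^3}z\bar w\,\eta_+(|f|^2)\lesssim\|wf\|\,\|f\|_1 .
$$
We apply this to the components of $\chi^+$ in the joint eigenspaces of $N$ and $T$. These spaces are mutually orthogonal for each of the three norms above. The Cauchy--Schwarz inequality and Lemma \ref{lem:weighted} give
\begin{equation}\label{unweight}
\|\Lambda^s\chi^+\|^2\lesssim\big\||w|\Lambda^{s+1}\chi^+\big\|\,\|\Lambda^{s-1}\chi^+\|_1\lesssim B_{s+1}\|\chi^+\|_s,\qquad s\ge1.
\end{equation}
The remaining derivatives are recovered from equation \eqref{rec}.

\begin{lem}\label{lem:H1}
Let $f=f_1+f_3+\ldots$ be a finite sum of smooth functions of odd positive modes, and let $G=\sum_{k\ge2}(Xf)_k$. Then $\|f\|_1\lesssim\|NG\|+\|\Lambda f\|$.
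\end{lem}

\begin{proof}
Since $X_+^*=-X_-$ and $[X_+,X_-]$ is a vector field with bounded coefficients, every smooth $u$ satisfies
\begin{equation}\label{pm}
\|X_-u\|^2\le\|X_+u\|^2+C\|u\|_1\|u\|.
\end{equation}
From $X_+f_{k-1}=G_k-X_-f_{k+1}$, we get
$$
\|X_+f_{k-1}\|^2-\|X_+f_{k+1}\|^2\le C\|f_{k+1}\|_1\big(\|f_{k+1}\|+\|G_k\|\big)+\|G_k\|^2 .
$$
Multiplying by $k$ and summing over $k=2,4,\ldots$, we find
$$
\|X_+f\|^2\lesssim\|f\|_1\big(\|Nf\|+\|NG\|\big)+\|NG\|^2 .
$$
Since $X_\pm,N,T$ span the complexified tangent bundle, $\|f\|_1^2\lesssim\|X_+f\|^2+\|X_-f\|^2+\|\Lambda f\|^2$. We use \eqref{pm} once more and absorb the factors $\|f\|_1$.
\end{proof}

Taking $f=\chi^+$ in Lemma \ref{lem:H1} and using \eqref{unweight}, we obtain $\|\chi^+\|_1\lesssim\|F\|_1+(B_2\|\chi^+\|_1)^{1/2}$. Hence $\|\chi^+\|_1\lesssim B_2$.

Now let $s=2m+1\ge3$ and take $f=L^m\chi^+$. Then $G$ is the part of modes $\ge2$ of $L^mF-[L^m,X]\chi^+$. The operators $[L^m,X_\pm]$ shift the mode by $\pm1$. By \eqref{Xpm}, the Leibniz rule and interpolation, they satisfy
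$$
\|[L^m,X_\pm]u\|\lesssim\|u\|_{s-1}+|\varphi|_{s+1}\|u\|.
$$
Applying this to $u=(N\pm1)\chi^+$, we get from Lemma \ref{lem:H1}
$$
\|\chi^+\|_s\lesssim\|F\|_s+\|\Lambda\chi^+\|_{s-1}+|\varphi|_{s+1}\|\chi^+\|_1 .
$$
Since $\Lambda$ and $L$ commute, Young's inequality and \eqref{unweight} give, for every $\epsilon>0$,
$$
\|\Lambda\chi^+\|_{s-1}\le\epsilon\|\chi^+\|_s+C_\epsilon\|\Lambda^s\chi^+\|\le2\epsilon\|\chi^+\|_s+C'_\epsilon B_{s+1}.
$$
We already know that $\chi^+$ is smooth, so the first term can be absorbed. With \eqref{interp}, this gives $\|\chi^+\|_s\lesssim B_{s+2}$ for odd $s$, and thus
\begin{equation}\label{tame}
\|\chi^+\|_s\lesssim B_{s+3}\qquad\mbox{for every integer }s\ge0.
\end{equation}
The constants do not depend on the number of modes of $F$. By linearity and density, the map $F\mapsto\chi^+$ extends to all smooth even $F$, and \eqref{rec} and \eqref{tame} remain valid.

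\subsection{The zero mode}
By \eqref{rec} and its complex conjugate, $b:=F-X(2\re\chi^+)$ is a real function of mode $0$. To divide it by $U$, we need it to vanish on $\partial\D$. Expand
$$
-\frac12e^{-2\varphi}b=\re\sum_{m\ge0}c_m\bar z^m\quad\mbox{on }\partial\D,\qquad c_0\in\R,
$$
and let $h:=\sum_{m\ge0}c_m\bar z^{m+1}$. Then $|h|_s\lesssim|e^{-2\varphi}b|_{s+2}$. Since $\partial h=0$, \eqref{modes} gives $X(\zeta h)=\bar\partial(Uh)$. This function has mode $0$ and equals $-e^{2\varphi}zh$ on $\partial\D$. Hence $b-X(2\re(\zeta h))$ vanishes on $\partial\D$, and
$$
\chi:=2\re(\chi^++\zeta h),\qquad\psi:=\frac{F-X\chi}{U}
$$
solve \eqref{lin}. By \eqref{app2}, $\psi$ is smooth and the division costs two derivatives. Together with \eqref{interp}, \eqref{tame} and the Sobolev embedding, this establishes the following statement.

\begin{prop}\label{prop:lin}
There is an integer $c$ such that, for every $\varphi\in\U$ and every even $F\in C^\infty(S^3,\R)$, equation \eqref{lin} has a real solution with $\chi\in C^\infty(S^3)$ odd, $\psi\in C^\infty(\D)$, and
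$$
|\chi|_s+|\psi|_s\lesssim|F|_{s+c}+|\varphi|_{s+c}|F|_0,\qquad\forall s\ge0.
$$
\end{prop}

\section{Realization of reversible perturbations}\label{sec:NM}

We first restate Proposition \ref{prop:lin} in terms of two-forms.

\begin{prop}\label{prop:forms}
There is an integer $c\ge4$ with the following property. For every $\varphi\in\U$ and every closed reversible two-form $\sigma$ on $S^3$, there are an $R$-invariant vector field $Y$ and $\psi\in C^\infty(\D,\R)$ such that
\begin{equation}\label{forms}
\sigma+\Lie_Y\omega_\varphi=d(\psi\lambda_\varphi),\qquad |Y|_s+|\psi|_s\lesssim|\sigma|_{s+c}+|\varphi|_{s+c}|\sigma|_0,\quad\forall s\ge0.
\end{equation}
\end{prop}

\begin{proof}
Let $\beta$ be the coclosed primitive of $\sigma$ for the round metric. Then $R^*\beta=-\beta$ and $|\beta|_s\lesssim|\sigma|_s$. The function $F=\beta(X)$ is even. Let $\chi,\psi$ be given by Proposition \ref{prop:lin}. Since $\lambda_\varphi(X)=U$, the one-form $\gamma=d\chi+\psi\lambda_\varphi-\beta$ vanishes on $X$. Hence there is a unique vector field $Y$ orthogonal to $X$ with $i_Y\omega_\varphi=\gamma$. It is $R$-invariant because $R^*\gamma=-\gamma$. Taking the exterior derivative gives the identity in \eqref{forms}. The estimate follows from Proposition \ref{prop:lin} and interpolation, after increasing $c$.
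\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
We use \eqref{iota} with $\varphi=\varphi_0$ to regard $\omega$ as a form on $S^3$ close to $\omega_{\varphi_0}$. By \eqref{Vphi}, \eqref{iota} and \eqref{app1}, it is enough to find $\varphi\in C^\infty(\D,\R)$, with $|\varphi-\varphi_0|_{2r}$ as small as we wish, and a diffeomorphism $\Phi$ of $S^3$ commuting with $R$ such that $\Phi^*\omega=\omega_\varphi$.

We follow Moser's scheme \cite{Moser}. The standard estimates for products, compositions and flows can be found in \cite{Hamilton}. Let $S_t$, $t\ge1$, be smoothing operators on functions and on vector fields of $S^3$, so that
$$
|S_tu|_{s+j}\lesssim t^j|u|_s,\qquad|u-S_tu|_s\lesssim t^{-j}|u|_{s+j},\qquad s,j\ge0.
$$
After averaging, we may assume that they commute with the rotations of $w$. They then preserve functions of mode $0$ and $R$-invariant vector fields. Let $t_0\ge2$ and $t_{n+1}=t_n^{3/2}$.

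We start from $\omega^0=\omega$ and $\varphi_0$. Given a closed reversible form $\omega^n$ and $\varphi_n\in\U$, let $\sigma_n=\omega^n-\omega_{\varphi_n}$, and let $Y_n,\psi_n$ be given by Proposition \ref{prop:forms} for $\varphi_n$ and $\sigma_n$. Put $Y_n'=S_{t_n}Y_n$ and $\psi_n'=S_{t_n}\psi_n$, let $\Psi_n$ be the time-one map of $Y'_n$, and define
$$
\omega^{n+1}:=\Psi_n^*\omega^n,\qquad\varphi_{n+1}:=\varphi_n+\psi'_n.
$$
The form $\omega^{n+1}$ is closed and reversible. By \eqref{forms},
\begin{equation}\label{error}
\begin{aligned}
\sigma_{n+1}={}&(\Psi_n^*\sigma_n-\sigma_n)+\big(\Psi_n^*\omega_{\varphi_n}-\omega_{\varphi_n}-\Lie_{Y'_n}\omega_{\varphi_n}\big)-d\big((e^{\psi'_n}-1-\psi'_n)\lambda_{\varphi_n}\big)\\
&+\Lie_{Y'_n-Y_n}\omega_{\varphi_n}-d\big((\psi'_n-\psi_n)\lambda_{\varphi_n}\big).
\end{aligned}
\end{equation}
Let $a=2c+4$. For $s\ge c+2$, let
$$
\epsilon_n=|\sigma_n|_0,\qquad M_n(s)=1+|\omega^n|_s+|\varphi_n|_{s+1},\qquad e_n(s)=\epsilon_n+t_n^{-s}M_n(s).
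$$
Since $|\sigma_n|_s\lesssim M_n(s)$, interpolation gives $|\sigma_n|_j\lesssim t_n^je_n(s)$ for $j\le s$. Assume that
\begin{equation}\label{hyp}
\varphi_n\in\U,\qquad|\varphi_n-\varphi_0|_{c+2}\le1,\qquad t_n^{c+2}e_n(s)\le1.
\end{equation}
By \eqref{forms} with the norm $|\cdot|_0$, we have
\begin{equation}\label{incr}
|Y'_n|_j+|\psi'_n|_j\lesssim t_n^{j+c}e_n(s),\qquad\forall j\ge0.
\end{equation}
So the first line of \eqref{error} is $\lesssim t_n^{a}e_n(s)^2$ in the $C^0$-norm. We also have $|Y_n|_{j-c}+|\psi_n|_{j-c}\lesssim M_n(j)$ for every $j\ge c$. So the second line is $\lesssim t_n^{c+1-s}M_n(s)$, and $|Y'_n|_{j+1}+|\psi'_n|_{j+1}\lesssim t_n^{c+1}M_n(j)$. We conclude that
\begin{equation}\label{step}
\epsilon_{n+1}\lesssim t_n^a\epsilon_n^2+t_n^{a-s}M_n(s),\qquad M_{n+1}(j)\lesssim t_n^{c+1}M_n(j),\quad\forall j\ge c.
\end{equation}
Notice that $t_0\cdots t_{n-1}\le t_n^2$, and that $C^n/t_n$ is bounded, uniformly in $n$ and $t_0\ge2$, for every constant $C$. Hence, if \eqref{hyp} holds at all steps before $n$, then
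\begin{equation}\label{high}
M_n(j)\lesssim t_n^aM_0(j),\qquad\forall j\ge c,
\end{equation}
with constants independent of $n$ and $t_0$.

Fix $\ell=\max\{2r,c+2\}$, $\mu=2a+\ell+c+2$ and $s=2\mu+2a$. We take $t_0$ large and assume that $|\omega-\omega_{\varphi_0}|_s\le t_0^{-\mu}$. We claim that \eqref{hyp} and $\epsilon_n\le t_n^{-\mu}$ hold for every $n$. This is clear for $n=0$. Suppose that it is true up to $n$. Then \eqref{step} and \eqref{high} give $\epsilon_{n+1}\lesssim t_n^{a-2\mu}$, and so $\epsilon_{n+1}\le t_{n+1}^{-\mu}$ because $\mu>2a$ and $t_0$ is large. By \eqref{high}, $e_i(s)\lesssim t_i^{-\mu}$ for $i\le n+1$. By \eqref{incr},
\begin{equation}\label{small}
\sum_{i\le n}\big(|Y'_i|_\ell+|\psi'_i|_\ell\big)\lesssim\sum_i t_i^{-1}\lesssim t_0^{-1}.
\end{equation}
Thus \eqref{hyp} holds at step $n+1$, which proves the claim.

It remains to prove convergence in $C^\infty$. Suppose that $\epsilon_n=O(t_n^{-\nu})$ for some $\nu\ge\mu$, and take an integer $s'\ge2\nu+2a$. By \eqref{high}, $e_n(s')=O(t_n^{-\nu})$, so \eqref{hyp} holds with $s'$ for large $n$. Then \eqref{step} gives $\epsilon_{n+1}=O(t_n^{a-2\nu})=O(t_{n+1}^{-\nu'})$, where $\nu'-2a=\frac43(\nu-2a)$. Repeating this, we see that $\epsilon_n=O(t_n^{-\nu})$ for every $\nu$. By \eqref{incr}, the series $\sum_n(|Y'_n|_j+|\psi'_n|_j)$ converges for every $j$. Therefore $\varphi_n\to\varphi$ and $\Psi_0\circ\cdots\circ\Psi_n\to\Phi$ in $C^\infty$. By \eqref{small}, $|\varphi-\varphi_0|_{2r}\lesssim t_0^{-1}$, and $\Phi$ is $C^1$-close to the identity, hence a diffeomorphism. It commutes with $R$, and $\sigma_n\to0$ means that $\Phi^*\omega=\omega_\varphi$.
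\end{proof}

\section{Ergodic potential wells}\label{sec:ergodic}

To apply Theorem \ref{thm:real}, we need a time-reversible version of Katok's example. We obtain it by the method of Anosov and Katok \cite{AK,Katok}, in the Baire category form introduced by Fathi and Herman \cite{FH}.

Let $\mathcal H$ be the space of smooth positive $R$-invariant functions on $\R^4\setminus\{0\}$ that are positively homogeneous of degree two, with the $C^\infty$-topology on the unit sphere. Let $\mathcal G$ be the group of symplectomorphisms of $\R^4\setminus\{0\}$ that commute with $R$ and with positive dilations. Write $I_j=(p_j^2+q_j^2)/2$ and $K_\alpha=\alpha_1I_1+\alpha_2I_2$, and let $\mathcal A$ be the closure in $\mathcal H$ of
$$
\{K_\alpha\circ\Psi:\ \alpha\in(0,\infty)^2,\ \Psi\in\mathcal G\}.
$$
The space $\mathcal A$ is completely metrizable. It contains $H_{V_0}$, as one sees by rescaling $q_j$ and $p_j$ by reciprocal factors. The functions $K_\alpha\circ\Psi$ with $\alpha_1/\alpha_2$ rational are dense in $\mathcal A$, and so are those with $\alpha_1/\alpha_2$ irrational.

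All energy surfaces of $K\in\mathcal H$ carry the same flow $\phi_K^t$, up to dilation. Let $\mu_K$ be the normalized Lebesgue measure on $\{K\le1\}$, and let $\mathcal C$ be the space of continuous real functions on $\R^4\setminus\{0\}$ that are invariant under positive dilations. On $\mathcal C$, integration against $\mu_K$ agrees with integration against the normalized Liouville measure. We denote by $\langle f\rangle$ the average of $f$ under the torus action generated by $I_1$ and $I_2$.

\subsection{Resonant oscillators}\label{sec:res}
Assume that $\alpha$ is a multiple of a vector $(m_1,m_2)$ of coprime positive integers. On $\{I_1I_2\ne0\}$, take action-angle coordinates in which $R$ changes the sign of both angles. A change of basis in $SL(2,\Z)$ gives new action-angle pairs $(J,\tau)$ and $(P,\xi)$, with $J=m_1I_1+m_2I_2$. The function $x=P/J$ ranges over a bounded open interval $\mathcal I$. The flow of $K_\alpha$ only translates $\tau$, the measure $\mu_{K_\alpha}$ is uniform in $(x,\xi,\tau)$, and
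$$
R(J,x,\xi,\tau)=(J,x,-\xi,-\tau).
$$

Let $Q=\mathcal I\times(0,\pi)$, and let $h_t(x,\xi)$ be a time-dependent Hamiltonian with compact support in $Q$. Extend it as an odd $2\pi$-periodic function of $\xi$. Then $Jh_t(x,\xi)$ is smooth on $\R^4\setminus\{0\}$, homogeneous of degree two and odd under $R$. Its flow lies in $\mathcal G$, preserves $J$, and induces the flow of $h_t$ in the variables $(x,\xi)$. Every compactly supported area-preserving diffeomorphism of the rectangle $Q$ is generated by such an $h_t$. It therefore lifts to an element of $\mathcal G$ that preserves $K_\alpha$.

\begin{lem}\label{lem:AK}
Assume that $\alpha_1/\alpha_2$ is rational. For every $f\in\mathcal C$ and $\epsilon>0$, there is $\Theta\in\mathcal G$ such that $K_\alpha\circ\Theta=K_\alpha$ and
$$
\Big\|\langle f\circ\Theta\rangle-\int f\,d\mu_{K_\alpha}\Big\|_{L^1(\mu_{K_\alpha})}<\epsilon .
$$
\end{lem}

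\begin{proof}
The lifts above commute with $R$ and with the flow of $K_\alpha$, and both of these preserve every torus orbit together with its Haar measure. So we may replace $f$ by its average under $R$ and this flow. Then $f$ is a uniformly continuous function of $(x,\xi)$, even in $\xi$. We need a compactly supported area-preserving diffeomorphism $\vartheta$ of $Q$ such that $x\mapsto\frac1\pi\int_0^\pi f(\vartheta(x,\xi))\,d\xi$ is $\epsilon$-close in mean to the average of $f$ over $Q$.

Divide $Q$ into $n\times n$ equal cells, on each of which $f$ oscillates by less than $\epsilon/2$. Refine this into a grid of $n^2\times n^2$ small rectangles. Each cell, and each column of the fine grid, contains $n^2$ small rectangles. Choose a permutation of the small rectangles that sends those of each column into $n^2$ different cells. For the corresponding piecewise translation, every vertical average of $f$ is within $\epsilon/2$ of the average over $Q$. By \cite[\S1]{AK}, a permutation of the rectangles of a grid coincides, outside a set of arbitrarily small area, with a smooth compactly supported area-preserving diffeomorphism. We take this diffeomorphism as $\vartheta$.
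\end{proof}

\subsection{Generic elements of $\mathcal A$}

\begin{prop}\label{prop:AK}
For $K$ in a residual subset of $\mathcal A$, the flow on $K^{-1}(1)$ is ergodic and has at most two periodic orbits.
\end{prop}

\begin{proof}
For $f\in\mathcal C$ and $\epsilon>0$, let $\mathcal E(f,\epsilon)$ be the set of $K\in\mathcal A$ such that
$$
\Big\|\frac1t\int_0^tf\circ\phi_K^{s}\,ds-\int f\,d\mu_K\Big\|_{L^1(\mu_K)}<\epsilon\quad\mbox{for some }t>0.
$$
This set is open. To see that it is dense, let $K=K_\alpha\circ\Psi$ with $\alpha_1/\alpha_2$ rational, and let $\Theta$ be given by Lemma \ref{lem:AK} for $f\circ\Psi^{-1}$. Then $K'=K_{\alpha'}\circ\Theta^{-1}\circ\Psi$ tends to $K$ as $\alpha'\to\alpha$. The map $\Theta^{-1}\circ\Psi$ takes $K'$, $\mu_{K'}$ and $f$ to $K_{\alpha'}$, $\mu_{K_{\alpha'}}$ and $f\circ\Psi^{-1}\circ\Theta$. If $\alpha'_1/\alpha'_2$ is irrational, the time averages under $K_{\alpha'}$ converge to the torus average. Moreover, $\mu_{K_{\alpha'}}\to\mu_{K_\alpha}$ in total variation. Hence $K'\in\mathcal E(f,\epsilon)$ for every such $\alpha'$ close to $\alpha$.

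If $K\in\mathcal E(f,\epsilon)$, then the Birkhoff average of $f$ is $\epsilon$-close to a constant in $L^1$, since the projection onto invariant functions is a contraction. So the flow is ergodic whenever $K$ belongs to all the sets $\mathcal E(f,1/j)$, where $j\geq 1$ and $f$ runs through a countable dense subset of $\mathcal C$.

For $j\ge1$, let $\mathcal P_j$ be the set of $K\in\mathcal A$ such that all closed orbits on $K^{-1}(1)$ of period at most $j$, including iterated ones, are nondegenerate, and at most two of them are prime. It contains every $K_\alpha\circ\Psi$ with $\alpha_1/\alpha_2$ irrational, so it is dense. It is also open. Indeed, let $K_n\to K\in\mathcal P_j$. Any sequence of closed orbits of $K_n$ of period at most $j$ has a subsequence converging to a nondegenerate orbit $\gamma^m$ of $K$, with $\gamma$ prime. By the implicit function theorem, its terms are eventually nondegenerate and equal to the $m$-th iterate of the continuation of $\gamma$. The proposition follows from Baire's theorem.
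\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
We may assume that $\delta$ is so small that (i) implies that the Hessian of $V$ is positive definite. Choose $K$ as in Proposition \ref{prop:AK} and close to $H_{V_0}$. The radial projection $\Sigma_{V_0}\to K^{-1}(E)$ commutes with $R$. It pulls the symplectic form back to a closed reversible form $\omega$, as close to $\omega_{V_0}$ as we wish. Since $\Delta V_0>0$, Theorem \ref{thm:real} applies. It gives a potential $V$ satisfying (i) and a diffeomorphism $\Sigma_V\to K^{-1}(E)$ that maps orbits onto orbits.

A flow preserving a smooth volume is ergodic if and only if every measurable union of orbits is a null set or has null complement. Diffeomorphisms preserve null sets, and this proves (ii). For the same reason, $\Sigma_V$ has at most two periodic orbits. Being strictly convex, it has at least two by \cite{HWZ}. This proves (iii).
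\end{proof}

\section{Potential wells with positive entropy}\label{sec:entropy}

Berger and Turaev \cite{BT} proved that the identity of the closed disk is a $C^\infty$-limit of smooth area-preserving diffeomorphisms with positive metric entropy. We insert one of these maps in a resonant oscillator.

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
As before, we take $\delta$ small enough to ensure strict convexity. After a small compactly supported change of $V_0$, we may assume that near the Hill region it has the form \eqref{V0} with $\alpha_1/\alpha_2$ rational. We rescale $q_j$ and $p_j$ and use the coordinates of section \ref{sec:res}. On $\Sigma_{V_0}$ the action $J$ is constant, and $\omega_{V_0}=J\,dx\wedge d\xi$.

Fix a closed disk in $Q$, and an area-preserving diffeomorphism of this disk that is $C^\infty$-close to the identity and has positive metric entropy. By extending and cutting off its generating function, we extend it to the time-$2\pi$ map of a $C^\infty$-small Hamiltonian $h(x,\xi,\tau)$, which is $2\pi$-periodic in $\tau$ and compactly supported in $Q$. Extend $h$ to negative $\xi$ by $h(x,-\xi,-\tau)=h(x,\xi,\tau)$, and by zero to the rest of $\Sigma_{V_0}$. The form
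$$
\omega=\omega_{V_0}-J\,dh\wedge d\tau
$$
is closed, reversible and $C^\infty$-close to $\omega_{V_0}$. The return map of $\ker\omega$ to the chosen disk in $\{\tau=0\}$ is the given diffeomorphism.

By Theorem \ref{thm:real}, the same map is the return map to a transverse closed disk for the flow of a nearby potential $V$. The return time is smooth and positive, and the measure induced on the disk by the Liouville measure is a multiple of the area. The orbits through this disk fill an invariant solid torus of positive volume. By Abramov's formula, the flow on this solid torus has positive entropy, and hence so does the flow on $\Sigma_V$.
\end{proof}

\appendix

\section{Radial functions}\label{sec:app}

Away from the circle $\{w=0\}$, the map $(z,w)\mapsto z$ is a submersion from $S^3$ to the open disk. Near this circle, $(\arg z,w)$ are coordinates on $S^3$, and $(\arg z,u)$, with $u=1-|z|^2=|w|^2$, are coordinates on $\D$. If $f$ is smooth and of mode $k\ge0$, then its restriction to real $w$ vanishes to order $k$ at $0$ and has the parity of $k$. By Whitney's theorem on even functions \cite{Whitney}, $f=w^kh(z)$ with $h\in C^\infty(\D)$.

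Now let $f$ have mode $0$. Omitting $\arg z$ from the notation and integrating the radial Laplacian, we find
$$
\partial_uf=\frac12\int_0^1t\,(\Delta_wf)(tw)\,dt,\qquad
\frac{f(w)-f(0)}{|w|^2}=\int_0^1t\log(1/t)\,(\Delta_wf)(tw)\,dt.
$$
The first formula shows that a derivative on $\D$ costs at most two derivatives on $S^3$. Thus
\begin{equation}\label{app1}
\|f\|_{C^s(\D)}\lesssim|f|_{2s}.
\end{equation}
The second formula shows that, if $f$ vanishes on $\partial\D$, then $f/|w|^2$ is smooth and
\begin{equation}\label{app2}
\big|f/|w|^2\big|_s\lesssim|f|_{s+2}.
\end{equation}

\end{document}
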